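\documentclass[12pt,a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\calB}{\mathcal B}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\IRS}{IRS}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Rad}{Rad}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}

\title{Stability and the Profinite Topology}
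\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A finitely-generated group is \emph{P-stable} if each of its almost actions on finite sets is close to an action. According to a conjecture of Arzhantseva and P\u{a}unescu, a finitely-presented amenable group is P-stable if and only if all of its quotients are residually-finite. We disprove this conjecture. Our counterexamples are finitely-presented, torsion-free, solvable and linear, and all quotients of their finite-index subgroups are residually-finite. They can be chosen to remain unstable when the number of points may be multiplied by a prescribed constant. By a different method, we construct a three-generated abelian-by-polycyclic group which remains unstable no matter how many points are added. Both obstructions come from invariant random subgroups.
\end{abstract}
\maketitle

\section{Introduction}

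Let $\Gamma$ be a finitely-generated group, and let $\pi\colon\FF\twoheadrightarrow\Gamma$ be a surjection from the free group on a finite set $S$. Following \cite{BLT}, a \emph{stability-challenge} for $\Gamma$ is a sequence $(X_n)_{n=1}^\infty$ of finite $\FF$-sets in which every $w\in\Ker\pi$ fixes a proportion $1-o(1)$ of the points. The basic question is whether such almost actions must come from actions.

\begin{defn}\label{def:stable}
Let $1\le K\le\infty$. The group $\Gamma$ is \emph{$K$-flexibly P-stable} if for every stability-challenge $(X_n)_{n=1}^\infty$ there are finite $\Gamma$-sets $Y_n$ with $|Y_n|\le K|X_n|$, and injections $f_n\colon X_n\to Y_n$, such that
\[
\Pr_{x\in X_n}\bigl(f_n(s\cdot x)\ne s\cdot f_n(x)\bigr)\longrightarrow0\qquad\text{for every }s\in S.
\]
For $K=1$ we say that $\Gamma$ is \emph{P-stable}, and for $K=\infty$ that it is \emph{very flexibly P-stable}.
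\end{defn}

The condition becomes weaker as $K$ grows. The study of P-stability was begun in \cite{GR} and \cite{AP}. For the flexible versions, see \cite{BL} and \cite{Willis}.

From the start, stability has been tied to the profinite topology. A sofic P-stable group is residually-finite \cite{GR}. Becker, Lubotzky and Thom \cite{BLT} proved that an amenable group is P-stable exactly when each of its invariant random subgroups (IRS) is a limit of IRSs supported on finite-index subgroups. They deduced that an amenable group with countably many subgroups is P-stable provided that its almost-normal subgroups (those with finitely many conjugates) are profinitely-closed. They also showed that Abels's groups are not P-stable, the obstruction being a central cyclic subgroup which is not profinitely-closed. Further positive results were obtained for the lamplighter group \cite{LL} and for the Grigorchuk group \cite{Zheng}.

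All of this agrees with Conjecture 1.2 of Arzhantseva and P\u{a}unescu \cite{AP}. For amenable groups, that conjecture takes the following form (see Section 8 of \cite{BLT}):
\begin{itemize}
\item[$(\ast)$] \emph{A finitely-presented amenable group is P-stable if and only if each of its normal subgroups is profinitely-closed.}
\end{itemize}
Our main result is that $(\ast)$ is false (see Theorem \ref{thm:main}):

\begin{thm}\label{thm:intro-main}
For every $1\le K<\infty$ there is a group $\Gamma$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ is finitely-presented, torsion-free, solvable, and linear over $\CC$.
\item Every almost-normal subgroup of $\Gamma$ is profinitely-closed. In particular, every quotient of $\Gamma$ is residually-finite.
\item $\Gamma$ is not $K$-flexibly P-stable. In particular, it is not P-stable.
\end{enumerate}
\end{thm}

Thus the countability assumption in the sufficient condition of \cite{BLT} cannot be dropped, even for finitely-presented linear groups.

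One might still hope that the profinite condition implies very flexible P-stability. Indeed, Willis \cite{Willis} recently proved that an amenable group is very flexibly P-stable if all of its \emph{finitely-generated} subgroups are profinitely-closed. Among finitely-generated groups, this hope fails as well (see Corollary \ref{cor:vf}):

\begin{thm}\label{thm:intro-vf}
There is a three-generated abelian-by-polycyclic group which is not very flexibly P-stable. Every quotient of every finitely-generated subgroup of this group is residually-finite.
\end{thm}

The group-theoretic tool behind Theorem \ref{thm:intro-main} is the following embedding theorem (see Propositions \ref{prop:fp} and \ref{prop:rf}):

\begin{thm}\label{thm:intro-embed}
Let $M$ be a finitely-generated $\ZZ[\ZZ^{2n}]$-module. Then there is a finitely-presented group $\Gamma(M)=U\rtimes\ZZ^{2n}$, with $U$ nilpotent of class at most two, such that:
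\begin{enumerate}[label=(\roman*)]
\item $M$ is a normal subgroup of $\Gamma(M)$ and is central in $U$, and $\ZZ^{2n}$ acts on it by the given action.
\item Every almost-normal subgroup of $\Gamma(M)$ is profinitely-closed.
\end{enumerate}
\end{thm}

Baumslag's classical theorem \cite{Baumslag} embeds $M\rtimes\ZZ^{2n}$ in a finitely-presented metabelian group. This does not help here, since an IRS of a subgroup need not be invariant under the ambient group. We need $M$ to be normal, and by \cite{BS} the modules which occur as normal subgroups of finitely-presented metabelian groups are severely restricted. Theorem \ref{thm:intro-embed} says that one additional step of nilpotency removes all restrictions.

Here is an outline of the proof of Theorem \ref{thm:intro-main}. We take $M$ to be a permutation module over $\ZZ^4$. A subgroup $H\le\Gamma(M)$ colors each basis element $b$ of $M$ according to the index of $H\cap\ZZ b$ in $\ZZ b$. Every translation-invariant random coloring with finitely many colors comes from an IRS, whereas finite-index subgroups give periodic colorings. So it suffices to find local rules which some coloring obeys everywhere, but which every periodic coloring violates at a definite proportion of the sites. Our rules describe the function $(i,j)\mapsto i\sqrt2\,\{j\sqrt2\}$ modulo $1$, up to a fixed precision. For a periodic coloring, Fourier analysis turns these approximate rules into exact identities between frequencies, and these identities produce a rational square root of $2$.

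Theorem \ref{thm:intro-vf} has a different source. We impose a relation which forces a certain element to have odd order in every finite action. We then use exponential growth to find almost actions in which this element has many cycles of length two.

Section \ref{sec:notation} fixes notation, and Section \ref{sec:irs} records the obstruction to stability that we use. Theorem \ref{thm:intro-embed} is proved in Section \ref{sec:groups}. The local rules are analyzed in Section \ref{sec:rules}. Theorems \ref{thm:intro-main} and \ref{thm:intro-vf} are proved in Sections \ref{sec:main} and \ref{sec:vf}, respectively.

We stress that it is the ``if'' direction of $(\ast)$ that we refute. We do not settle the ``only if'' direction, and we do not know whether Theorem \ref{thm:intro-main} holds with $K=\infty$ (see Question \ref{q:vf}).

\section{Notation and Conventions}\label{sec:notation}

Our commutator convention is $[g,h]=ghg^{-1}h^{-1}$. Unadorned tensor products are over $\ZZ$. A subgroup is \emph{profinitely-closed} if it is an intersection of finite-index subgroups.

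We write $\Sub(\Gamma)$ for the space of subgroups of $\Gamma$, with the topology induced from $\{0,1\}^\Gamma$. A set $C\subset\Sub(\Gamma)$ is clopen if and only if membership of $H$ in $C$ depends only on the intersection of $H$ with some fixed finite set. We write $\IRS(\Gamma)$ for the set of conjugation-invariant Borel probability measures on $\Sub(\Gamma)$.

Let $\TT=\RR/\ZZ$. For $x$ in $\RR$ or $\TT$, let $\|x\|$ be the distance from $x$ to $\ZZ$, let $\{x\}\in[0,1)$ be its fractional part, and let $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. Then $4\|x\|\le|\ee(x)-1|\le2\pi\|x\|$. For $x\in\RR$, put $\lfloor x\rceil=\lfloor x+\frac12\rfloor$. The symbol $\EE$ denotes the average over a finite set.

\section{Invariant random subgroups and flexible stability}\label{sec:irs}

\begin{defn}
For a clopen set $C\subset\Sub(\Gamma)$, let $\val(C)$ be the supremum, over the finite-index subgroups $H\le\Gamma$, of the proportion of the conjugates of $H$ which lie in $C$.
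\end{defn}

The next proposition is a form of the easier half of the criteria in \cite{BLT} and \cite{Willis}. We include the short proof.

\begin{prop}\label{prop:criterion}
Let $\Gamma$ be finitely-generated and amenable, let $\mu\in\IRS(\Gamma)$, and let $C\subset\Sub(\Gamma)$ be clopen.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma$ is $K$-flexibly P-stable with $K<\infty$, then $\mu(C)\le K\cdot\val(C)$.
\item If $\Gamma$ is very flexibly P-stable and $\val(C)=0$, then $\mu(C)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\Gamma$ is amenable, there is a stability-challenge $(X_n)_{n=1}^\infty$ such that the law of $\Stab_\FF(x)$, for a uniform $x\in X_n$, converges to the law of $\pi^{-1}(H)$, for a $\mu$-random $H$ (Proposition 6.6 and Lemma 7.9 of \cite{BLT}). Take $Y_n$ and $f_n$ as in Definition \ref{def:stable}.

Choose a finite $W\subset\FF$ such that membership of $H$ in $C$ is determined by $\pi^{-1}(H)\cap W$. For all but $o(|X_n|)$ points $x\in X_n$, we have $f_n(w\cdot x)=w\cdot f_n(x)$ for every $w\in W$. As $f_n$ is injective, the same elements of $W$ then fix $x$ and $f_n(x)$. Hence, at least $(\mu(C)-o(1))|X_n|$ points of $Y_n$ have their stabilizer in $C$. Counting orbit by orbit, there are at most $\val(C)|Y_n|$ such points. Both claims follow.
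\end{proof}

\section{A family of finitely-presented solvable groups}\label{sec:groups}

\subsection{The construction}

Let $Q=\ZZ^{2n}$, with basis $\sigma_1,\tau_1,\dotsc,\sigma_n,\tau_n$. Let $\Lambda=\ZZ[Q]$, write $q^v\in\Lambda$ for the monomial corresponding to $v\in Q$, and put $s_i=q^{\sigma_i}$ and $t_i=q^{\tau_i}$. As in Baumslag's construction, consider the ring
\[
R=\Lambda/(t_i-1-s_i\mid 1\le i\le n)=\ZZ\bigl[x_i^{\pm1},(1+x_i)^{-1}\mid 1\le i\le n\bigr],
\]
where $x_i$ is the image of $s_i$. We make $R\otimes R$ a $\Lambda$-module by letting $Q$ act diagonally.

\begin{lem}\label{lem:free}
The $\Lambda$-module $R\otimes R$ is free of rank $2^n$, with a basis containing $1\otimes1$.
\end{lem}

\begin{proof}
By taking tensor products, it suffices to treat $n=1$. Then $R\otimes R$ is obtained from $\ZZ[x,y]$ by inverting $x,y,1+x,1+y$, and $s,t$ act as multiplication by $xy$ and $(1+x)(1+y)$. These two polynomials are algebraically independent and generate the ring $\ZZ[xy,x+y]$, over which $\ZZ[x,y]$ is free with basis $1,x$. Now invert $st$.
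\end{proof}

Fix a $\Lambda$-linear map $\lambda\colon R\otimes R\to\Lambda$ with $\lambda(1\otimes1)=1$.

Let $M$ be a $\Lambda$-module generated by $z_1,\dotsc,z_m$. We list each generator twice, by setting $z_{l+m}=z_l$ for $1\le l\le m$. Define
\[
\beta\colon R^{2m}\times R^{2m}\to M,\qquad\beta(a,b)=\sum_{l=1}^{2m}\lambda(a_l\otimes b_l)\,z_l .
\]
This map is bi-additive, and $\beta(q^va,q^vb)=q^v\beta(a,b)$.

\begin{defn}
Let $U$ be the group on the set $R^{2m}\times R^{2m}\times M$ with product
\[
(a,b,z)(a',b',z')=\bigl(a+a',\,b+b',\,z+z'+\beta(a,b')\bigr).
\]
The group $Q$ acts on $U$ coordinatewise, by automorphisms. Put $\Gamma(M)=U\rtimes Q$.
\end{defn}

We identify $M$ with $0\times0\times M$. Then $M$ is central in $U$ and normal in $\Gamma(M)$, and
\begin{equation}\label{eq:comm}
[(a,b,z),(a',b',z')]=\beta(a,b')-\beta(a',b).
\end{equation}
The quotient $V=U/M$ is the $\Lambda$-module $R^{4m}$. So $\Gamma(M)$ is solvable, and it is torsion-free if $M$ is.

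\subsection{Finite presentation}

The proof below combines an induction on Euclidean distance in $Q$, as in Bieri and Strebel \cite{BS}, with a device familiar from Abels's group \cite{Abels}: a commutator is shown to be central by writing it in two ways. This is the reason for listing each generator twice.

\begin{prop}\label{prop:fp}
The group $\Gamma(M)$ is finitely-presented, and so are all of its quotients.
\end{prop}

\begin{proof}
Let $E\subset U$ consist of the standard basis vectors $\mathbf a_l$ and $\mathbf b_l$, $1\le l\le2m$, of the two copies of $R^{2m}$. Since $[\mathbf a_l,\mathbf b_l]=z_l$, the group $\Gamma(M)$ is generated by $E$ and $Q$. Call $e,f\in E$ \emph{paired} if $\{e,f\}=\{\mathbf a_l,\mathbf b_l\}$ for some $l$. Let $e\mapsto e'$ be the involution of $E$ which changes the index by $m$. For $v\in Q$, write $e(v)$ for the conjugate of $e$ by $v$.

In $\Gamma(M)$ we have
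\begin{equation}\label{eq:triangle}
e(\tau_i)=e(0)\,e(\sigma_i)\qquad(e\in E,\ 1\le i\le n).
\end{equation}
By \eqref{eq:comm}, the following statement also holds for every $d\in Q$:
\begin{itemize}
\item[$P(d)$:] For all $e,f\in E$ and all $u,v\in Q$ with $u-v=d$,
\[
[e(u),f(v)]=\begin{cases}[e'(u),f'(v)]&\text{if $e,f$ are paired,}\\ 1&\text{otherwise.}\end{cases}
\]
\end{itemize}
Up to conjugation by $Q$, each $P(d)$ consists of finitely many relations. Moreover, $P(d)$ is equivalent to $P(-d)$.

Give $Q\otimes\RR$ the Euclidean norm for which the planes $\Pi_i=\RR\sigma_i+\RR\tau_i$ are pairwise orthogonal, and each $T_i=\{0,\sigma_i,\tau_i\}$ is an equilateral triangle of side $1$. Then $|d|^2\in\ZZ$ for $d\in Q$. Write $d_i$ for the component of $d$ in $\Pi_i$, and call $d$ \emph{short} if $|d_i|\le1$ for all $i$. Let $G$ be the quotient of the free product of $Q$ with the free group on $E$ by the relations \eqref{eq:triangle} and the relations $P(d)$ for short $d$. Then $G$ is finitely-presented, and it maps onto $\Gamma(M)$.

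We claim that $P(d)$ holds in $G$ for every $d$, and argue by induction on $|d|^2$. We may assume that $|d_i|>1$ for some $i$. The six unit vectors of $Q\cap\Pi_i$ form a regular hexagon. Choose two consecutive ones, $w_1$ and $w_2$, each making an angle of at most $\pi/3$ with $-d_i$. Then
\[
|d+w_j|^2\le|d|^2-|d_i|+1<|d|^2\qquad(j=1,2),
\]
so $P(d+w_1)$ and $P(d+w_2)$ hold. The triangle $\{0,w_1,w_2\}$ is a translate of $T_i$ or of $-T_i$. After replacing $d,w_1,w_2$ by their negatives if necessary, we may assume that it is a translate of $T_i$.

Let $u-v=d$ and $u_j=u+w_j$. The elements $e(u),e(u_1),e(u_2)$ commute, as the differences of their arguments are short. So \eqref{eq:triangle} gives
\begin{equation}\label{eq:split}
e(u)=e(u_1)^{\epsilon_1}e(u_2)^{\epsilon_2},
\end{equation}
with signs $\epsilon_1,\epsilon_2$ which do not depend on $e$. If $e,f$ are not paired, then $f(v)$ commutes with both factors, and hence with $e(u)$.

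If $e,f$ are paired, put
\[
c_j=[e(u_j),f(v)]=[e'(u_j),f'(v)].
\]
For $k=1,2$, the element $e(u_k)$ commutes with $e'(u_j)$ since $u_k-u_j$ is short, and with $f'(v)$ by $P(d+w_k)$. So it commutes with $c_j$. By symmetry, so does $e'(u_k)$. Now apply the identities $[gh,y]=g[h,y]g^{-1}[g,y]$ and $[g^{-1},y]=g^{-1}[g,y]^{-1}g$ to \eqref{eq:split}, once for $e$ and once for $e'$. We get
\[
[e(u),f(v)]=c_2^{\epsilon_2}c_1^{\epsilon_1}=[e'(u),f'(v)],
\]
which proves the claim.

Let $N$ be the normal subgroup of $G$ generated by the elements $e(v)$. By the claim, $[\mathbf a_l(u),\mathbf b_l(v)]$ commutes with each generator whose index is not $l$. It equals $[\mathbf a_l'(u),\mathbf b_l'(v)]$, so it also commutes with those of index $l$. Hence, $[N,N]$ is central in $N$.

For each $e\in E$, the elements $e(v)$ generate an abelian group. By \eqref{eq:triangle}, this group is a quotient of the $\Lambda$-module $R$. Taking commutators therefore gives a surjection of $\Lambda$-modules $(R\otimes R)^{2m}\to[N,N]$. By Lemma \ref{lem:free}, $[N,N]$ is a Noetherian $\Lambda$-module. So is $N/[N,N]$, and $G/N\cong Q$. It follows that $G$ satisfies the ascending chain condition on normal subgroups. Thus, every normal subgroup of $G$ is the normal closure of a finite set, and every quotient of $G$ is finitely-presented.
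\end{proof}

\subsection{The profinite topology}

We use P.~Hall's theorem \cite{Hall} that a finitely-generated module over the integral group ring of a finitely-generated abelian group is residually-finite, i.e., its finite-index submodules intersect trivially.

\begin{prop}\label{prop:rf}
Every almost-normal subgroup of $\Gamma(M)$ is profinitely-closed.
\end{prop}

\begin{proof}
An almost-normal subgroup is normal in a finite-index subgroup $\Delta\le\Gamma(M)$. So it suffices to show that every quotient of such a $\Delta$ is residually-finite. Given a non-trivial element of a quotient, we may factor out a normal subgroup which is maximal among those avoiding it. We are thus reduced to the following claim: if a quotient $G$ of $\Delta$ has an element $g\ne1$ which lies in every non-trivial normal subgroup of $G$, then $G$ is finite.

Put $U_0=\Delta\cap U$, $M_0=\Delta\cap M$, $V_0=U_0/M_0\le V$ and $Q_0=\Delta/U_0\le Q$. Let $\overline U$ and $\overline M$ be the images of $U_0$ and $M_0$ in $G$. Note that $M$, $V$ and $R\otimes R$ are Noetherian over the group ring of any finite-index subgroup of $Q$.

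The center $Z$ of $\overline U$ is a $\ZZ[Q_0]$-module containing $\overline M$. It is finitely-generated, because $\overline M$ is a subquotient of $M$ and $Z/\overline M$ is a subquotient of $V$. Its non-zero submodules are normal in $G$, so they all contain $g$. By Hall's theorem, $Z$ is finite. In particular, $\overline M$ is finite.

Next we show that $Z$ has finite index in $\overline U$. Commutators define a bi-additive $Q_0$-equivariant map $\omega\colon V_0\times V_0\to\overline M$. It suffices to show that $\Rad\omega=\{v\mid\omega(v,V_0)=0\}$ has finite index in $V_0$.

Let $Q_1\le Q_0$ be a finite-index subgroup which acts trivially on $\overline M$, and let $\Lambda_1=\ZZ[Q_1]$. Let $I$ and $R_1$ be the kernel and the image of $\Lambda_1\to R$. Write $f\mapsto f^*$ for the involution of $\Lambda_1$ with $(q^v)^*=q^{-v}$. Then $\omega(f^*v,w)=\omega(v,fw)$ for all $f\in\Lambda_1$. Since $I$ annihilates $V$, it follows that $V_0/\Rad\omega$ is a finitely-generated module over the ring $\Lambda_1/(I+I^*)$.

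Consider the additive map
\[
R_1\otimes R_1\to\Lambda_1/(I+I^*),\qquad f\otimes h\mapsto fh^* .
\]
It is onto, and it is constant on the orbits of the diagonal action of $Q_1$. Since $R$ is torsion-free, $R_1\otimes R_1$ embeds in $R\otimes R$, and so it is a finitely-generated $\Lambda_1$-module. Therefore, $\Lambda_1/(I+I^*)$ is finitely-generated as an abelian group, and hence so is $V_0/\Rad\omega$. The latter group is annihilated by $|\overline M|$, so it is finite.

We have shown that $\overline U$ is finite. Therefore $G$ is polycyclic, and hence residually-finite. A finite-index normal subgroup avoiding $g$ must be trivial, so $G$ is finite.
\end{proof}

This completes the proof of Theorem \ref{thm:intro-embed}.

\subsection{Linearity}

\begin{lem}\label{lem:linear}
Assume that $M=\bigoplus_{l=1}^mD_l$, where $D_l=\ZZ[Q/L_l]$ with $Q/L_l$ torsion-free, and that $z_l$ is the unit of $D_l$. Then $\Gamma(M)$ is linear over $\CC$.
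\end{lem}

\begin{proof}
The rings $R$ and $D_l$ are finitely-generated domains of characteristic zero, so they embed in $\CC$. The group $Q$ embeds in $R^\times$. Hence $\Gamma(M)/M=R^{4m}\rtimes Q$ acts faithfully by affine maps of $R^{4m}$, and is linear. It remains to find, for each $l\le m$, a representation whose kernel meets $M$ only in elements with zero $l$-th component.

Let $J=(R\otimes R)\otimes_\Lambda D_l$. This is an $(R\otimes R)$-algebra which is free of rank $2^n$ over $D_l$, and $\lambda$ induces a $D_l$-linear map $\lambda\colon J\to D_l$. Let $(a,b,z)\in U$ send $(\alpha,\xi,\eta,\gamma)\in D_l\oplus J\oplus J\oplus D_l$ to
\[
\bigl(\alpha',\ \xi+(1\otimes b_l)\gamma,\ \eta+(1\otimes b_{l+m})\gamma,\ \gamma\bigr),
\]
where
\[
\alpha'=\alpha+\lambda\bigl((a_l\otimes1)\xi+(a_{l+m}\otimes1)\eta\bigr)+z^{(l)}\gamma
\]
and $z^{(l)}$ is the $l$-th component of $z$. Let $v\in Q$ send the same vector to $\bigl(q^v\alpha,(1\otimes q^v)\xi,(1\otimes q^v)\eta,\gamma\bigr)$. The definition of $\beta$ shows that the first formula is an action of $U$. The $\Lambda$-linearity of $\lambda$ shows that conjugating it by $v$ gives the action of $(q^va,q^vb,q^vz)$. This is the required representation.
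\end{proof}

\section{Local rules without approximate periodic solutions}\label{sec:rules}

\subsection{The rules}

For an integer $P\ge10$, let $\Sigma_P=\{0,\frac1P,\dotsc,\frac{P-1}P\}\subset\RR$. A \emph{$P$-configuration} consists of fourteen functions
\[
X_0,\dotsc,X_4\colon\ZZ\to\Sigma_P,\qquad Y_{rs}\colon\ZZ^2\to\Sigma_P\quad(1\le r,s\le3).
\]
A \emph{site} is a point $(i,i',j,j')\in\ZZ^4$. Given a site, put $(j_1,j_2,j_3)=(j,j',j+j')$, and define the integers
\begin{align*}
c(j,j')&=\lfloor X_1(j)+X_2(j')-X_3(j+j')\rceil,\\
d(j)&=\lfloor X_1(j)+\sqrt2-X_1(j+1)\rceil .
\end{align*}
Both have absolute value at most $2$. Write $x\sim y$ if $\|x-y\|\le5/P$.

\begin{defn}\label{def:valid}
A $P$-configuration is \emph{valid} at the site $(i,i',j,j')$ if:
\begin{enumerate}[label=(R\arabic*)]
\item $X_1(j)+X_2(j')\sim X_3(j+j')$ and $X_0(i)+X_1(j)\sim X_4(i+j)$.
\item $X_1(j+1)\sim X_1(j)+\sqrt2$.
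\item $Y_{1s}(i,j_s)+Y_{2s}(i',j_s)\sim Y_{3s}(i+i',j_s)$ for $s=1,2,3$.
\item $Y_{11}(i,j)+Y_{12}(i,j')-Y_{13}(i,j+j')\sim c(j,j')X_0(i)$.
\item $Y_{11}(i,j)-Y_{11}(i,j+1)\sim d(j)X_0(i)$.
\item $Y_{11}(i+1,j)-Y_{11}(i,j)\sim\sqrt2\,X_1(j)$.
\end{enumerate}
It is \emph{periodic} if, for some $N\ge1$, all fourteen functions have period $N$ in each variable. In this case, validity depends only on the class of the site in $(\ZZ/N\ZZ)^4$.
\end{defn}

The rules are modeled on a bracket polynomial. For such functions see \cite{BeL}, and for periodic approximation of systems of linear forms see \cite{CS}.

\begin{lem}\label{lem:complete}
For every $P\ge10$, some $P$-configuration is valid at all sites.
\end{lem}

\begin{proof}
First ignore the restriction to $\Sigma_P$. Let each $X$ be the function $j\mapsto\{j\sqrt2\}$, and each $Y$ the function $(i,j)\mapsto\{i\sqrt2\,\{j\sqrt2\}\}$. The expressions defining $c$ and $d$ are then integers, and all six rules hold exactly modulo $1$. For (R5), this is because
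\[
i\sqrt2\,\bigl(\{j\sqrt2\}-\{(j+1)\sqrt2\}\bigr)=i\sqrt2\,\bigl(d(j)-\sqrt2\bigr)=d(j)\,i\sqrt2-2i .
\]
The other rules are immediate. Now round all values down to $\Sigma_P$. This leaves $c$ and $d$ unchanged, and creates an error of at most $5/P$ in each rule.
\end{proof}

\subsection{Periodic configurations}

We need a version of the linearity test of Blum, Luby and Rubinfeld \cite{BLR}, with its standard Fourier-analytic proof \cite{BCHKS}. Let $\TT_N=\frac1N\ZZ/\ZZ$.

\begin{lem}\label{lem:blr}~
\begin{enumerate}[label=(\roman*)]
\item If $\alpha\in\TT_N$, $a\in\TT$ and $\EE_{x\in\ZZ/N\ZZ}\|\alpha x+a\|<\frac1{2\pi}$, then $\alpha=0$.
\item For every $\epsilon>0$ there is $\delta>0$, independent of $N$, with the following property. If $f_1,f_2,f_3\colon\ZZ/N\ZZ\to\TT$ satisfy
\[
\EE_{x,y}\|f_1(x)+f_2(y)-f_3(x+y)\|\le\delta,
\]
then there are $\alpha\in\TT_N$ and $a_1,a_2,a_3\in\TT$, with $a_1+a_2=a_3$, such that $\EE_x\|f_s(x)-\alpha x-a_s\|\le\epsilon$ for $s=1,2,3$.
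\end{enumerate}
\end{lem}

\begin{proof}
(i) The hypothesis gives $|\EE_x\ee(\alpha x+a)-1|<1$, while $\EE_x\ee(\alpha x+a)=0$ for $\alpha\ne0$.

(ii) Put $F_s(\alpha)=\EE_x\ee(f_s(x)-\alpha x)$ and $\eta=2\pi\delta$. Then $\sum_{\alpha\in\TT_N}|F_s(\alpha)|^2=1$, and
\[
1-\eta\le\bigl|\EE_{x,y}\ee(f_1(x)+f_2(y)-f_3(x+y))\bigr|\le\sum_{\alpha\in\TT_N}|F_1(\alpha)F_2(\alpha)F_3(\alpha)| .
\]
By Cauchy--Schwarz, some $\alpha$ has $|F_1(\alpha)|\ge1-\eta$. All other values of $|F_1|$ are then at most $\sqrt{2\eta}$, so $|F_2(\alpha)F_3(\alpha)|\ge1-\eta-\sqrt{2\eta}$. Write $F_s(\alpha)=|F_s(\alpha)|\,\ee(a_s)$. Then
\[
\EE_x|\ee(f_s(x))-\ee(\alpha x+a_s)|^2=2-2|F_s(\alpha)|,
\]
which tends to $0$ with $\delta$. The hypothesis now forces $\|a_1+a_2-a_3\|$ to tend to $0$ with $\delta$ as well, so we may replace $a_3$ by $a_1+a_2$.
\end{proof}

\begin{prop}\label{prop:sound}
There is $P\ge10$ such that every periodic $P$-configuration is valid at a proportion of at most $1-\frac1P$ of the sites.
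\end{prop}

\begin{proof}
Assume otherwise, and choose for each $P$ a counterexample, of period $N=N(P)$. All objects below depend on $P$, all variables range over $\ZZ/N\ZZ$, and we let $P\to\infty$. Write $f\approx g$ if the average of $\|f-g\|$ over all variables tends to $0$. Say that a statement holds for \emph{most} values of the variables if it holds for a proportion tending to $1$. Each of the six rules then holds with $\approx$ in place of $\sim$.

\emph{Step 1: a rational frequency.} Apply Lemma \ref{lem:blr}(ii) to both halves of (R1). They share the function $X_1$, so by Lemma \ref{lem:blr}(i) they give the same frequency for large $P$. Thus, there are $\alpha\in\TT_N$ and $a_0,\dotsc,a_3\in\TT$, with $a_1+a_2=a_3$, such that
\[
X_s(x)\approx\alpha x+a_s\qquad(s=0,1,2,3).
\]
By (R2), $\|\alpha-\sqrt2\|\to0$. From now on, regard $\alpha$ as a rational number in $\frac1N\ZZ$, chosen so that $\alpha\to\sqrt2$. Since $\alpha^2\to2$ and $\alpha^2\ne2$,
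\begin{equation}\label{eq:irr}
\alpha^2\notin\ZZ\qquad\text{for large }P.
\end{equation}

For $s=1,2,3$, let $y_s(x)$ be a real number congruent to $\alpha x+a_s$ modulo $1$ and nearest to $X_s(x)$. Then $\EE_x|y_s(x)-X_s(x)|\to0$. The left-hand sides below are integers, and they are close in mean to the expressions defining $c$ and $d$. So, for most $(j,j')$,
\begin{equation}\label{eq:y}
\begin{aligned}
y_1(j)+y_2(j')-y_3(j+j')&=c(j,j'),\\
y_1(j)+\alpha-y_1(j+1)&=d(j).
\end{aligned}
\end{equation}

\emph{Step 2: exact identities between frequencies.} Apply Lemma \ref{lem:blr}(ii) to (R3), with the value of $j_s$ held fixed. By Markov's inequality, we get functions $\gamma_s\colon\ZZ/N\ZZ\to\TT_N$ and $b_s\colon\ZZ/N\ZZ\to\TT$ such that
\[
Y_{1s}(i,x)\approx\gamma_s(x)\,i+b_s(x)\qquad(s=1,2,3).
\]
Substitute this and $X_0(i)\approx\alpha i+a_0$ into (R4) and (R5), recalling that $c$ and $d$ are bounded integers. In each case we obtain an expression which is $\approx0$ and which, for fixed $(j,j')$, is an affine function of $i$ with slope in $\TT_N$. By Lemma \ref{lem:blr}(i), the slope vanishes for most $(j,j')$. That is, for most $(j,j')$ we have equalities in $\TT$:
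\begin{equation}\label{eq:gamma}
\begin{aligned}
\gamma_1(j)+\gamma_2(j')-\gamma_3(j+j')&=c(j,j')\,\alpha,\\
\gamma_1(j)-\gamma_1(j+1)&=d(j)\,\alpha .
\end{aligned}
\end{equation}
Finally, (R6) gives $\gamma_1(j)\approx\sqrt2\,X_1(j)\approx\alpha y_1(j)$.

Define $\varphi_s\colon\ZZ/N\ZZ\to\TT$ by $\varphi_s=\gamma_s-\alpha y_s$. Then $\varphi_1\approx0$. By \eqref{eq:y} and \eqref{eq:gamma}, for most $(j,j')$,
\begin{align}
\varphi_1(j)+\varphi_2(j')&=\varphi_3(j+j'),\label{eq:add}\\
\varphi_1(j)-\varphi_1(j+1)&=\alpha^2.\label{eq:step}
\end{align}

\emph{Step 3: the contradiction.} Let $\epsilon=\frac1{30}$, and take $\delta$ from Lemma \ref{lem:blr}(ii). Fix $P$ so large that \eqref{eq:irr} holds, $\EE_j\|\varphi_1(j)\|\le\epsilon$, equation \eqref{eq:add} fails for a proportion of at most $\delta$ of the pairs, and \eqref{eq:step} holds for at least half of all $j$.

Being an exact equality, \eqref{eq:add} survives multiplication by any integer $t\ge0$. So, for each $t$ there are $\xi_t\in\TT_N$ and $\theta_t\in\TT$ with
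\[
\EE_j\|t\varphi_1(j)-\xi_tj-\theta_t\|\le\epsilon,
\]
and we may take $\xi_0=\theta_0=0$. Comparing $t$ with $t+1$ gives
\[
\EE_j\|(\xi_{t+1}-\xi_t)j+\theta_{t+1}-\theta_t\|\le3\epsilon<\tfrac1{2\pi},
\]
so $\xi_{t+1}=\xi_t$ by Lemma \ref{lem:blr}(i). Hence $\xi_t=0$ for every $t$. Together with \eqref{eq:step}, this yields
\[
\tfrac12\|t\alpha^2\|\le\EE_j\|t\varphi_1(j)-t\varphi_1(j+1)\|\le2\epsilon\qquad\text{for all }t\ge0.
\]
But by \eqref{eq:irr}, some $t$ satisfies $\|t\alpha^2\|\ge\frac14$. As $\frac18>2\epsilon$, this is a contradiction.
\end{proof}

\section{The main theorem}\label{sec:main}

Let $\calB$ be the disjoint union of five copies of $\ZZ$ and nine copies of $\ZZ^2$, namely, the domains of the fourteen functions of a configuration. We let a site $(i,i',j,j')\in\ZZ^4$ act on $\calB$ by translations, as follows. It translates the domains of $X_0,\dotsc,X_4$ by $i$, $j$, $j'$, $j+j'$ and $i+j$, respectively. It translates the domain of $Y_{rs}$ by $(i_r,j_s)$, where $(i_1,i_2,i_3)=(i,i',i+i')$. Each of the fourteen domains is a single orbit.

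For $k\ge1$, let $\calB_k$ be the disjoint union of $k$ copies of $\calB$. The group $Q=(\ZZ^4)^k$ acts on the $l$-th copy through its $l$-th factor. Let $M_k=\ZZ[\calB_k]$ be the corresponding permutation module, with one generator chosen from each orbit.

The following theorem proves Theorem \ref{thm:intro-main}.

\begin{thm}\label{thm:main}
Let $P$ be as in Proposition \ref{prop:sound}, and let $\Gamma_k=\Gamma(M_k)$.
\begin{enumerate}[label=(\roman*)]
\item $\Gamma_k$ is finitely-presented, torsion-free, solvable and linear over $\CC$, and all of its almost-normal subgroups are profinitely-closed.
\item $\Gamma_k$ is not $K$-flexibly P-stable for any $K<(1-\frac1P)^{-k}$. In particular, $\Gamma_1$ is not P-stable.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Propositions \ref{prop:fp} and \ref{prop:rf} and Lemma \ref{lem:linear}. We turn to (ii).

A function $\omega\colon\calB_k\to\Sigma_P$ is a $k$-tuple of $P$-configurations. Call it valid at $v=(v_1,\dotsc,v_k)\in Q$ if its $l$-th configuration is valid at $v_l$ for every $l$. Put $\omega^v(b)=\omega(v\cdot b)$. Then $\omega$ is valid at $v$ if and only if $\omega^v$ is valid at $0$.

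For $H\le\Gamma_k$, define $\omega_H\colon\calB_k\to\Sigma_P$ as follows. If $\ell b\in H$ for some $1\le\ell\le P$, take the least such $\ell$ and put $\omega_H(b)=(\ell-1)/P$. Otherwise, put $\omega_H(b)=0$. Since $M_k$ is central in $U$, an element $g\in\Gamma_k$ acts on $M_k$ through its image $v\in Q$. Hence,
\begin{equation}\label{eq:equivariant}
\omega_{g^{-1}Hg}=\omega_H^v .
\end{equation}
The set
\[
C=\{H\in\Sub(\Gamma_k)\mid\omega_H\text{ is valid at }0\}
\]
is clopen, because validity at $0$ involves only finitely many values of $\omega_H$.

Suppose that $H$ has finite index. By \eqref{eq:equivariant}, $\omega_H$ is invariant under the image of $H$ in $Q$, so each of its $k$ configurations is periodic. Again by \eqref{eq:equivariant}, the proportion of the conjugates of $H$ which lie in $C$ equals the proportion of $v\in Q$ at which $\omega_H$ is valid. This is a product of $k$ proportions, each bounded by Proposition \ref{prop:sound}. Therefore,
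\[
\val(C)\le\left(1-\tfrac1P\right)^k .
\]

On the other hand, let $\Omega\subset\Sigma_P^{\calB_k}$ be the set of functions which are valid at every $v\in Q$. It is compact and $Q$-invariant, and it is non-empty by Lemma \ref{lem:complete}. As $Q$ is amenable, $\Omega$ carries a $Q$-invariant probability measure. Let $\mu$ be its image under the continuous map
\[
\omega\mapsto H_\omega=\bigoplus_{b\in\calB_k}\bigl(1+P\omega(b)\bigr)\ZZ b\ \le\ M_k .
\]
We have $g^{-1}H_\omega g=H_{\omega^v}$ for $g$ and $v$ as above, so $\mu\in\IRS(\Gamma_k)$. Moreover, $\omega_{H_\omega}=\omega$, so $\mu(C)=1$. The group $\Gamma_k$ is amenable, and Proposition \ref{prop:criterion}(i) completes the proof.
\end{proof}

\begin{rem}
The proof shows that the algebraic $\ZZ^4$-action on $(\ZZ/P\ZZ)^{\calB}$ has an invariant measure which is not a limit of periodic ones. For the role of periodic measures in Hilbert--Schmidt stability, see \cite{ES}, \cite{LV} and \cite{Yaari}.

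The proof of (ii) also applies verbatim to the permutational wreath product $M_1\rtimes\ZZ^4$, which is not finitely-presented. The stability theorem of \cite{LL} is formulated for permutational wreath products of finitely-generated abelian groups. Our example shows that it cannot hold for all actions having several orbits with different stabilizers. This has no bearing on ordinary wreath products, such as the lamplighter group.
\end{rem}

\section{Very flexible stability}\label{sec:vf}

The IRS of Section \ref{sec:main} is an obstruction because of the \emph{frequency} with which a local pattern occurs. We now construct an IRS exhibiting a local pattern which does not occur in any finite action.

Let $G$ be a finitely-generated amenable group, and assume that $a,b\in G$ generate a free submonoid. Consider the left $\ZZ[G]$-module
\[
M=\ZZ[G]\big/\ZZ[G](1-2a-2b),
\]
and write $m\in M$ for the image of $1$. Let $D=\ZZ[\frac12]/\ZZ$, with the discrete topology. Additive homomorphisms $\chi\colon M\to D$ correspond, via $c(g)=\chi(gm)$, to functions $c\colon G\to D$ satisfying
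\begin{equation}\label{eq:canopy}
c(g)=2c(ga)+2c(gb)\qquad(g\in G).
\end{equation}
A non-zero solution takes values of unbounded order, so it cannot be periodic. Nevertheless, there is a non-zero invariant random solution. The idea is that most vertices of a large finite binary tree are near its leaves, as in the construction of the canopy tree \cite{AW}.

\begin{lem}\label{lem:canopy}
There is a random solution $c$ of \eqref{eq:canopy}, whose law is invariant under left translations, such that $c(1)$ has order exactly $2$ with probability at least $\frac16$.
\end{lem}

\begin{proof}
Fix $k\ge1$. Let $A\subset G$ be the random set which contains each element independently with probability $2^{-k}$. Let $W$ be the set of words in $a,b$ of length less than $k$, including the empty word. These are $2^k-1$ distinct elements of $G$. Define
\[
c_k(g)=\sum_{w\in W}\mathbf 1_{gw\in A}\cdot2^{|w|-k}\ \in D .
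\]
The law of $c_k$ is invariant under left translations. We make three observations.

First, sorting the non-empty words by their first letter, and noting that words of length $k$ would contribute integers, we get
\[
c_k(g)-2c_k(ga)-2c_k(gb)=\mathbf 1_{g\in A}\cdot2^{-k}.
\]
So $c_k$ satisfies \eqref{eq:canopy} at any given $g$ with probability $1-2^{-k}$.

Second, if $2^jc_k(g)\ne0$ then $gw\in A$ for some $w$ of length less than $k-j$. There are fewer than $2^{k-j}$ such words, so $\Pr(2^jc_k(g)\ne0)\le2^{-j}$ for all $j\ge0$.

Third, $c_k(1)$ has order $2$ whenever $A\cap W$ consists of a single word, of length $k-1$. This event has probability
\[
2^{k-1}\cdot2^{-k}\bigl(1-2^{-k}\bigr)^{2^k-2}\ge\tfrac1{2e}>\tfrac16 .
\]

Each set $\{x\in D\mid2^jx=0\}$ is finite. So, by the second observation, the laws of the $c_k$ are tight on $D^G$. Any subsequential limit is invariant, satisfies \eqref{eq:canopy} almost surely by the first observation, and satisfies the required bound by the third.
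\end{proof}

\begin{thm}\label{thm:vf}
The group $\Gamma=M\rtimes G$ is not very flexibly P-stable.
\end{thm}

\begin{proof}
The group $\Gamma$ is finitely-generated and amenable. Consider the clopen set
\[
C=\{H\in\Sub(\Gamma)\mid 2m\in H,\ m\notin H\}.
\]
Since $gm=2(gam+gbm)$ for every $g\in G$, we have $M=2M$. So the image of $M$ in any finite quotient of $\Gamma$ has odd order. It follows that a finite-index subgroup containing $2m$ also contains $m$. That is, $\val(C)=0$.

Let $\chi\colon M\to D$ be the random homomorphism given by Lemma \ref{lem:canopy}, and let $\mu$ be the law of $\Ker\chi$. Then $\mu$ is invariant under $G$ by the lemma, and under $M$ because $M$ is abelian. So $\mu\in\IRS(\Gamma)$, and $\mu(C)\ge\frac16$. Now apply Proposition \ref{prop:criterion}(ii).
\end{proof}

The following corollary proves Theorem \ref{thm:intro-vf}.

\begin{cor}\label{cor:vf}
Let $\kappa=\frac{3+\sqrt5}2$, and let $G$ be the group generated by the affine maps $a\colon x\mapsto\kappa x$ and $b\colon x\mapsto\kappa x+1$ of $\RR$. Then $\Gamma=M\rtimes G$ is three-generated and abelian-by-polycyclic, and it is not very flexibly P-stable. Every quotient of every finitely-generated subgroup of $\Gamma$ is residually-finite, and every almost-normal subgroup of $\Gamma$ is profinitely-closed.
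\end{cor}

\begin{proof}
Since $\kappa$ is a unit of $\ZZ[\kappa]\cong\ZZ^2$, the group $G\le\ZZ[\kappa]\rtimes\ZZ$ is polycyclic. A word of length $\ell$ in $a,b$ is the map $x\mapsto\kappa^\ell x+\sum_{r<\ell}\epsilon_r\kappa^r$, where the digits $\epsilon_r\in\{0,1\}$ record its letters. As $\kappa>2$, the map determines the word. So Theorem \ref{thm:vf} applies to $\Gamma=\langle a,b,m\rangle$.

By a theorem of Jategaonkar \cite{Jat} and Roseblade \cite{Ros}, finitely-generated abelian-by-polycyclic groups are residually-finite. This class contains all quotients of finitely-generated subgroups of $\Gamma$. In particular, it contains $N_\Gamma(H)/H$ for every almost-normal $H\le\Gamma$, so $H$ is profinitely-closed.
\end{proof}

The proof of Lemma \ref{lem:canopy} relies on exponential growth, while Theorem \ref{thm:intro-embed} applies to modules over abelian groups. So our two constructions do not combine, and we ask:

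\begin{question}\label{q:vf}
Let $\Gamma$ be a finitely-presented amenable group all of whose almost-normal subgroups are profinitely-closed. Is $\Gamma$ very flexibly P-stable?
\end{question}

\end{document}
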